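# Near-Optimal Matchings in Graph Streams Require Polynomially Many Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every constant $\varepsilon>0$, a semi-streaming algorithm needs $\Omega(1/\sqrt{\varepsilon})$ passes to find a $(1-\varepsilon)$-approximate maximum matching, even in bipartite graphs. The best previous lower bound was $\Omega(\log(1/\varepsilon))$. Since $O(1/\varepsilon^2)$ passes suffice, the pass complexity is $(1/\varepsilon)^{\Theta(1)}$. With a smaller exponent, our bound extends to every $\varepsilon\ge 1/\log n$. The results are unconditional and hold for arbitrary randomized algorithms.

## 1. Introduction

A streaming algorithm reads the edges of an $n$-vertex graph $G$ in an adversarial order, in one or more passes. It is *semi-streaming* if it uses $n\cdot\mathrm{polylog}\,n$ bits of memory [FKM+05]. It is a *$(1-\varepsilon)$-approximation* if, with probability at least $2/3$, it ends by outputting a matching of $G$ whose size is at least $1-\varepsilon$ times the maximum. We allow unlimited computation and free random bits.

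Assadi, Behnezhad, Khanna and Li [ABKL23] obtained a $(1-o(1))$-approximation in one pass with slightly subquadratic space, and related the space needed to Ruzsa–Szemerédi (RS) graphs. In semi-streaming space, one pass cannot beat the ratio $1/2$ [AJX26]. So the cost of a near-optimal matching in near-linear space is measured in passes, and the question is how the number of passes depends on $\varepsilon$.

### Previous results

**Upper bounds.** $O(1/\varepsilon^2)$ passes suffice for bipartite graphs [ALT21] and, by recent work, for general graphs [Ter26, Che26]. Alternatively, $O(\varepsilon^{-1}\log n)$ passes suffice [AG18, Ass24].

**Lower bounds.**

- Konrad and Naidu [KN24] showed that two passes cannot beat $8/9$.
- Assadi and Sundaresan [AS23] proved that $\Omega(\log(1/\varepsilon))$ passes are needed, even to estimate the matching size, under a hypothesis on the density of RS graphs.
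- Liu, Naidu, Nguyen and Sundaresan [LNNS26] proved unconditionally that $p$ passes cannot beat $1-3^{-p}$. This again gives $\Omega(\log(1/\varepsilon))$ passes.

Exact matching needs $\Omega(\log n/\log\log n)$ passes [GO16]. Lower bounds polynomial in $1/\varepsilon$ were known for size estimation in space *sublinear* in $n$ [AN21]. For semi-streaming algorithms, the gap between the upper and lower bounds was exponential.

### New results

All logarithms are base 2. Define
$$\varepsilon_p=\frac{p^{p-1}}{(p+1)^{p+1}}\ \ge\ \frac1{e\,p(p+1)}.$$

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $p\ge1$, $\delta\in(0,1)$, $D\ge2$ and $n\ge4$ satisfy*
$$\log n\ \ge\ \big(C(p/\delta)^4\log\log n\big)^p\,\log D .$$
*If $\varepsilon\le(1-\delta)\varepsilon_p$, then every $p$-pass $(1-\varepsilon)$-approximation for $n$-vertex bipartite graphs uses more than $Dn$ bits.*

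*If also $D\ge\log n$, the same bound holds for the total communication of two-party protocols with $p$ alternating messages, where the edges are split between the parties and the last receiver outputs the matching.*

For fixed $p$ and $\delta$, the space bound is $n^{1+\Omega(1/(\log\log n)^p)}$. Thus, for constant $\varepsilon$, a semi-streaming algorithm needs $p(p+1)\ge 1/(e\varepsilon)$, that is, **$\Omega(1/\sqrt\varepsilon)$ passes**. This holds however its space depends on $\varepsilon$, and even when the stream is a one-sided vertex-arrival stream. The ratio $1-\varepsilon_p$ improves on [LNNS26] for every $p\ge4$.

Theorem 1 applies to semi-streaming algorithms as long as $p=o(\log\log n/\log\log\log n)$. Our second theorem reaches polylogarithmically many passes.

**Theorem 2.** *For every sufficiently large $p$ and every $n\ge2^{p^5}$, every $p$-pass $(1-p^{-22})$-approximation for $n$-vertex bipartite graphs uses more than $2^pn$ bits.*

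**Corollary 3.** *Fix $a>0$. For all sufficiently large $n$ and all $\varepsilon\in[1/\log n,\,1/20]$, a $(1-\varepsilon)$-approximation using $n\log^a n$ bits needs at least $\varepsilon^{-1/88}$ passes.*

For $\varepsilon=1/\log n$ this gives $(\log n)^{\Omega(1)}$ passes, where the earlier bounds give at most $O(\log\log n)$. We have not optimized the exponents in Theorem 2 and Corollary 3.

### The idea

The constructions of [KN24, LNNS26] replace each edge of an RS graph by a hard instance for one fewer pass. Each level of nesting shrinks the hard part of the matching by a constant factor, so $p$ levels give $\varepsilon=2^{-\Theta(p)}$.

We also use a hierarchy of hidden indices, but we connect the levels *in series* and use very unbalanced RS graphs. In each of them the left side is $q$ times larger than the right side, and each induced matching covers all but about a $1/q$ fraction of the right side. We route many disjoint paths through $p$ levels. The hidden edges of one level deliver the paths to the left endpoints of the hidden matchings of the next.

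We never select the right endpoints. At each level, about a $1/q$ fraction of the paths become reachable by wrong edges, and we give those paths up. A product structure stops this damage from spreading. The factor $q$ is paid in only one coordinate at a time, so it does not compound either.

With $q=p+1$, a constant fraction of the paths stay hidden, and the graph has only $O(p^2)$ vertices per path. This proves Theorem 1. For Theorem 2 we also secret-share the hidden indices, which lets all levels use RS graphs of the same size.

## 2. Three tools

For a random variable $Y$ with values in a specified finite set, write
$$\Delta(Y\mid Z)=\mathbb E_Z\,\mathrm{TV}\big(\mathrm{Law}(Y\mid Z),\ \text{uniform}\big).$$
By convexity, conditioning on more variables can only increase $\Delta$. If $Y$ has $t$ possible values, a guess for $Y$ computed from $Z$ is correct with probability at most $1/t+\Delta(Y\mid Z)$.

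Suppose a table $T$ has $M$ independent uniform entries and is independent of $X'$, and $\Pi$ takes at most $2^S$ values. Then $\sum_e I(T(e);\Pi\mid X')\le S$. Pinsker's inequality and concavity give
$$\mathbb E_e\,\Delta(T(e)\mid \Pi,X')\le\sqrt{S/M}.\tag{1}$$

### 2.1 From paths to matchings

We use a standard reduction. Consider a layered digraph with a set $A$ of *sources* in its first layer. All vertices of the last layer are *sinks*. Let $W$ be the number of non-sinks. A vertex is *reachable* if it can be reached from $A$.

The associated bipartite graph has a left vertex $v^+$ for each non-sink $v$ and a right vertex $v^-$ for each vertex $v$. It has an edge $u^+v^-$ for each arc $u\to v$. It also has an *identity edge* $v^+v^-$ for each $v$ that is neither a source nor a sink.

**Lemma 4.** *If there are $f$ vertex-disjoint source–sink paths, there is a matching of size $W-|A|+f$. Conversely, a matching of size at least $W-|A|+f$ contains the arcs of at least $f$ vertex-disjoint source–sink paths.*

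*Proof.* For the first claim, take the arcs of the paths and the identity edges of all vertices off the paths. The only unmatched left vertices are the unused sources.

For the converse, start a walk at each source, moving from $u$ to $v$ when $u^+$ is matched to $v^-$. A walk never uses an identity edge: a source has none, and after the walk enters $v$, the vertex $v^-$ is already matched. The walks are disjoint. Each ends at a sink or at an unmatched left vertex, and at most $|A|-f$ left vertices are unmatched. ∎

### 2.2 An unbalanced RS gadget

The gadget uses nearly orthogonal vectors, as in [FLN+02, GKK12, Kap13]. Theorem 1 needs only the case $\ell=1$. The layered version is in the spirit of the unique-path graphs of [Hes03].

**Lemma 5.** *Let $t,g\ge2$ and $q>\ell\ge1$ be integers, and put $\lambda=\lceil2\log t\rceil$. There are sets $R,L$ with*
$$|L|=q|R|,\qquad \log|R|=6g^2\lambda\log(qg\lambda),$$
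*and injections $\sigma_{J,h}:R\to L$, for $J\in[t]$ and $0\le h<\ell$, with the following property.*

*Let $\sigma_{J,\ell}$ be the identity on $R$. Form a digraph whose layers $0,\dots,\ell-1$ are copies of $L$ and whose layer $\ell$ is $R$. For all $J\in[t]$, $y\in R$ and $h\in[\ell]$, include an arc $\sigma_{J,h-1}(y)\to\sigma_{J,h}(y)$ labelled $(J,y)$.*

*Then for each $I\in[t]$ there is a set $B_I\subseteq R$ of density at least $1-\ell/q-3/g$ such that every path from $\sigma_{I,0}(R)$ to a vertex $y\in B_I$ uses only arcs labelled $(I,y)$.*

*Proof.* Put $w=g\lambda$. Two random words of length $w$ over an alphabet of size $6g$ agree in at least $\lambda$ positions with probability at most
$$\binom w\lambda(6g)^{-\lambda}\le(e/6)^\lambda<t^{-2}.$$
So there are $t$ words that pairwise agree in at most $\lambda$ positions. Replacing each letter by its indicator vector gives $u_1,\dots,u_t\in\{0,1\}^d$, where $d=6gw$, with
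$$\langle u_J,u_J\rangle=w,\qquad 0\le\langle u_I,u_J\rangle\le\lambda\quad(I\ne J).$$

Let $R=\mathbb Z_{qw}^d$ and $L=R\times\{0,\dots,q-1\}$. Let $\phi_J(y)\in\{0,\dots,qw-1\}$ be the residue of $\langle u_J,y\rangle$, and let $a_J(y)=\lfloor\phi_J(y)/w\rfloor$. For $h<\ell$ define
$$\sigma_{J,h}(y)=\big(y-(a_J(y)-h)u_J,\ a_J(y)\big).$$
This map is injective. Its first component $x$ satisfies
$$\phi_J(x)=hw+(\phi_J(y)\bmod w).\tag{2}$$

Let $B_I$ consist of the $y$ with
$$\ell w+q\lambda\le\phi_I(y)<qw-q\lambda\qquad\text{and}\qquad(\phi_I(y)\bmod w)\ge\lambda .$$
For uniform $y$, the value $\phi_I(y)$ is uniform. Hence $B_I$ has the stated density.

Consider a path from $\sigma_{I,0}(R)$ to $y\in B_I$ with labels $(J_1,y_1),\dots,(J_\ell,y_\ell)$. Let $x_0,\dots,x_{\ell-1}$ be the first components of its vertices before $y$. We have $\phi_I(x_0)<w$ by (2), and $x_h=x_{h-1}+u_{J_h}$ for $1\le h<\ell$. Therefore
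$$\phi_I(x_{\ell-1})=\phi_I(x_0)+\sum_{h<\ell}\langle u_I,u_{J_h}\rangle<\ell w.\tag{3}$$

The last arc adds $c\,u_{J_\ell}$ for an integer $c$ with $|c|\le q$. If $J_\ell\ne I$, this moves $\phi_I$ by cyclic distance at most $q\lambda$, contradicting $y\in B_I$. So the last label is $(I,y)$, and (2) gives $\phi_I(x_{\ell-1})\ge(\ell-1)w+\lambda$.

If some earlier $J_h$ differed from $I$, then (3) would give $\phi_I(x_{\ell-1})<(\ell-1)w+\lambda$. Hence every $J_h$ equals $I$. The maps $\sigma_{I,h}$ are injective, so every $y_h$ equals $y$. ∎

### 2.3 Pointer tables

Fix $k\ge1$, finite sets $R_0,\dots,R_k$, and positive integers $t_0=1,t_1,\dots,t_{k+1}$. Put $N_i=|R_0|\cdots|R_i|$.

A *level-$i$ entry* is a pair $(\omega_{\le i},J)$ with $\omega_{\le i}\in R_0\times\dots\times R_i$ and $J\in[t_i]$. A table $T_i$ assigns a value in $[t_{i+1}]$ to each of these $N_it_i$ entries. Given tables $T_0,\dots,T_k$, define
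$$I_0(\omega)=1,\qquad I_{i+1}(\omega)=T_i(\omega_{\le i},I_i(\omega)).$$
Note that $I_i(\omega)$ depends only on the coordinates $\omega_{<i}$.

The next lemma is a round-by-round pointer-chasing argument in the style of [NW93]. A closely related table problem appears in [LNNS26].

**Lemma 6.** *Let $X_0,\dots,X_k$ be independent. Suppose $T_i$ is a function of $X_i$ and each entry of $T_0$ is uniform. Let $\Pi$ be the transcript of a deterministic blackboard protocol of one of these forms:*

- *(a) Each $X_i$ has its own player. There are $k$ rounds, in each of which the players speak in the order $k,k-1,\dots,0$.*
- *(b) Alice holds the $X_i$ with $i$ odd, and Bob holds the others. They send $k+1$ alternating messages, Alice first.*

*Let $\eta_i=\mathbb E_e\,\Delta(T_i(e)\mid\Pi,X_{-i})$, where $e$ is a uniform level-$i$ entry and $X_{-i}$ denotes all inputs except $X_i$. Then, for uniform $\omega$,*
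$$\mathbb E_\omega\,\Delta(I_{k+1}(\omega)\mid\Pi,X_0)\le\eta_1+\dots+\eta_k .$$

*Proof.* In case (a), let $\Pi_j$ be the transcript through player $j$'s message in round $j$. In case (b), let $\Pi_j$ be the first $j$ messages. Put $\Pi_{k+1}=\Pi$. In both cases:

- the holder of $X_0$ is silent in $\Pi_1$;
- the holder of $X_j$ is silent between $\Pi_j$ and $\Pi_{j+1}$, and does not hold $X_{j-1}$.

Let $Z_j=(\Pi_j,X_0,\dots,X_{j-2})$ and fix $\omega$. The first property gives $\Delta(I_1\mid Z_1)=0$.

Conditioned on $Z_j$, different players' inputs are independent, by the rectangle property of protocols. By the second property, $Z_{j+1}$ is determined by $Z_j$ and the inputs of the players other than the holder of $X_j$. Hence
$$\mathrm{Law}(T_j\mid Z_{j+1})=\mathrm{Law}(T_j\mid Z_j).$$

Let $d(J)\in[0,1]$ be the distance of $\mathrm{Law}(T_j(\omega_{\le j},J)\mid Z_j)$ from uniform. It is a function of $Z_j$ and $J$. Since $Z_{j+1}$ determines $I_j$,
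$$\Delta(I_{j+1}\mid Z_{j+1})=\mathbb E\,d(I_j)\le\Delta(I_j\mid Z_j)+\frac1{t_j}\sum_J\mathbb E\,d(J).$$
Averaged over $\omega$, the last term is at most $\eta_j$. Sum over $j=1,\dots,k$, and note that $Z_{k+1}$ includes $(\Pi,X_0)$. ∎

## 3. Proof of Theorem 1

### Parameters

Put
$$k=p,\quad q=k+1,\quad g=\lceil50k/\delta\rceil,\quad \Lambda=\lceil10^4k^6D/\delta^2\rceil,\quad t_{k+1}=\lceil10/\delta\rceil .$$
Let $R_{k+1}=L_{k+1}=\mathbb Z_{t_{k+1}}$, and set $\sigma^{k+1}_J(y)=y+J$.

For $i=k,k-1,\dots,1$ in turn, put
$$F_i=R_{i+1}\times\dots\times R_{k+1},\qquad t_i=\Lambda|F_i|,$$
and apply Lemma 5 with parameters $t_i,g,q$ and $\ell=1$. This gives sets $R_i,L_i$, injections $\sigma^i_J:R_i\to L_i$, and sets $B^i_I\subseteq R_i$ of density at least $1-1/q-3/g$. They satisfy
$$y\in B^i_I\ \text{ and }\ \sigma^i_J(y)\in\sigma^i_I(R_i)\quad\Longrightarrow\quad J=I.\tag{4}$$

Let $F_0=R_1\times\dots\times R_{k+1}$ and $n_0=(2kq+1)|F_0|$. We check that $n_0\le n$. Put $x_i=\log(\Lambda|F_i|)$. Then $x_k=O((k/\delta)\log D)$, and
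$$x_{i-1}=x_i+\log|R_i|\le x_i\big(1+18g^2\log(3qgx_i)\big).$$
As long as $x_i\le\log n$, the factor in parentheses is $O((k/\delta)^3\log\log n)$. For $C$ large enough, the hypothesis of the theorem therefore gives $x_0\le\log n$ by induction. So $n_0\le\Lambda|F_0|\le n$.

Let $R_0$ be a set of size $\lfloor n/n_0\rfloor$, and let $\Omega=R_0\times\dots\times R_{k+1}$.

### The graph

Choose the tables $T_0,\dots,T_k$ independently and uniformly.

For $1\le i\le k+1$, the layer $V_i$ is the product $\Omega$ with the factor $R_i$ replaced by $L_i$. For $\omega\in\Omega$ and $J\in[t_i]$, let $v_i(\omega,J)\in V_i$ be obtained from $\omega$ by replacing $\omega_i$ with $\sigma^i_J(\omega_i)$.

For $1\le i\le k$, the *level-$i$ arcs* are
$$v_i(\omega,J)\ \longrightarrow\ v_{i+1}\big(\omega,\,T_i(\omega_{\le i},J)\big)\qquad(\omega\in\Omega,\ J\in[t_i]).$$
An arc generated more than once is kept once. The sources are the $|\Omega|$ vertices $v_1(\omega,I_1(\omega))$.

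There are $|\Omega|$ sinks and $W=kq|\Omega|$ non-sinks. Let $G$ be the associated bipartite graph. It has $n_0|R_0|\ge n/2$ vertices, and we pad it to $n$ vertices with isolated ones. Then
$$n\le2(2kq+1)|\Omega|\le10k^2|\Omega|.\tag{5}$$

Each $\omega\in\Omega$ has a *planted path*, with vertices $v_i(\omega,I_i(\omega))$ for $i=1,\dots,k+1$. These paths are vertex-disjoint. Indeed, such a vertex displays every coordinate of $\omega$ except $\omega_i$. The coordinates $\omega_{<i}$ determine $I_i(\omega)$, and injectivity then determines $\omega_i$. By Lemma 4, the maximum matching of $G$ has size $W$.

### Large matchings use many planted arcs

Call a prefix $\omega_{\le i}$ *good* if $\omega_j\in B^j_{I_j(\omega)}$ for all $1\le j\le i$. The *prefix* of a vertex in $V_{i+1}$ consists of its coordinates $0,\dots,i$.

**Claim.** *If an arc has a reachable tail and its head has a good prefix, then the arc lies on a planted path.*

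*Proof.* We use induction on the level $i$. Suppose the arc is generated by $(\omega,J)$, so its head has prefix $\omega_{\le i}$. Its tail $v_i(\omega,J)$ is reachable and has the good prefix $\omega_{<i}$.

The tail lies on a planted path. For $i=1$ this is because it is a source. For $i>1$ it follows by applying the inductive hypothesis to the last arc of a path from a source to the tail.

That planted path has the same prefix $\omega_{<i}$, so $\sigma^i_J(\omega_i)\in\sigma^i_{I_i(\omega)}(R_i)$. Now (4) gives $J=I_i(\omega)$. ∎

Since $I_j(\omega)$ depends only on $\omega_{<j}$, for every choice of tables the fraction of sinks with a good prefix is at least
$$(1-1/q-3/g)^k\ge\rho-3k/g,\qquad\text{where }\rho=\Big(\frac{k}{k+1}\Big)^k\ge\frac1e .$$

By Lemma 4, a matching of size at least $(1-\varepsilon)W$ contains paths from the sources to all but an $\varepsilon kq$ fraction of the sinks. Also $\varepsilon kq\le(1-\delta)\rho$. By the claim, the fraction of sinks matched along their planted arc is at least
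$$\delta\rho-3k/g\ge0.3\,\delta .$$

A planted arc into a sink with prefix $\omega_{\le k}$ reveals $I_{k+1}(\omega)$: it is the difference between the last coordinates of the head and the tail. So, given an output matching, we guess this value for each sink from its matched edge, and guess arbitrarily if the sink is unmatched. Whenever the output is a $(1-\varepsilon)$-approximation, at least a $0.3\delta$ fraction of these guesses are correct.

### The lower bound

Suppose a $k$-pass algorithm uses at most $Dn$ bits. Fix its random bits so that it succeeds with probability at least $2/3$ over the tables.

Let block $i$ of the stream, for $0\le i\le k$, consist of all edges at the right vertices $v^-$ with $v\in V_{i+1}$. This block depends only on $X_i:=T_i$. Present the blocks in the order $k,\dots,0$, with the edges grouped by right vertex. This is a one-sided vertex-arrival stream.

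Writing down the memory state after every block gives a protocol of form (a) in Lemma 6. Its transcript determines the output. By (5), its length is
$$S\le k(k+1)Dn\le20k^4D|\Omega| .$$

For $i\ge1$, the table $T_i$ has $N_it_i=\Lambda|\Omega|$ entries. So (1) gives
$$\eta_i\le\sqrt{20k^4D/\Lambda}<\frac{\delta}{20k}.$$
By Lemma 6, the guess for a random sink is correct with probability at most
$$\frac1{t_{k+1}}+\sum_i\eta_i<0.15\,\delta .$$
But it is correct with probability at least $\frac23\cdot0.3\delta=0.2\delta$. This contradiction proves the streaming bound.

For two parties, give the odd blocks to the first speaker and the even blocks to the other. Treat the output matching as message $k+1$. It has at most $n^n$ possible values, so $S\le Dn+n\log n\le2Dn$. The same calculation applies, using form (b) of Lemma 6. ∎

## 4. Hiding a table

In Section 3, $t_i$ had to exceed $|F_i|$, since otherwise the algorithm could store $T_i$. This made the gadgets grow rapidly from level to level. We now encode each table entry so that reading it in few passes costs nearly $|F_i|$ bits.

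Fix positive integers $b,m,r$. An *encoding* consists of $m$ *strands*. Strand $h$ has $r+1$ *components*: permutations $\pi_{h,1},\dots,\pi_{h,r}$ of $[2b]$, and a function $z_h:[2b]\to\{0,1\}$. The *value* of the encoding is the $b$-bit string
$$\mathrm{val}(a)=\bigoplus_{h=1}^m z_h\big(\pi_{h,r}\circ\dots\circ\pi_{h,1}(a)\big),\qquad a\in[b].$$
Let $\nu$ be the uniform distribution on encodings, and let $\nu_s$ be $\nu$ conditioned on $\mathrm{val}=s$.

In this section each component has its own player, and a protocol has $r$ rounds. In each round the strands take turns, and the players of strand $h$ speak in the order $z_h,\pi_{h,r},\dots,\pi_{h,1}$.

The first lemma follows the hybrid-and-XOR approach of [AN21]. We give a full proof.

**Lemma 7.** *Suppose every message has $c\ge1$ bits and $b\ge512r^4c$. Then, for every $s$, the transcript distributions under $\nu$ and $\nu_s$ are within total variation distance $b\,2^{-m}$. This also holds for randomized protocols, with the coins included in the transcript.*

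*Proof.* By averaging, assume the protocol is deterministic.

*Hybrids.* Let $\nu^{(a)}$ be $\nu$ conditioned on $\mathrm{val}$ agreeing with $s$ in positions $1,\dots,a$. It suffices to show that consecutive hybrids give transcripts within distance $2^{-m}$.

Fix $a$. In every strand, condition on the full trajectories of the points of $[b]\setminus\{a\}$ and on the bits they read. Under $\nu$, the bit $\mathrm{val}(a)$ is uniform and independent of this data. So the data has the same law under $\nu^{(a-1)}$ and $\nu^{(a)}$.

Under $\nu^{(a-1)}$, the components are now independent. Each permutation is a uniform bijection between two sets of $b+1$ free positions, and each $z_h$ is uniform on $b+1$ free positions.

Let $Y_h\in\{\pm1\}$ encode the bit read by $a$ in strand $h$, and let $Y=\prod_hY_h$. The next hybrid conditions on a value of the uniform sign $Y$. This changes the transcript law by exactly $\frac12\mathbb E\,|\mathbb E[Y\mid\Pi]|$.

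*One strand.* Consider any protocol among the players of a single strand. Apply Lemma 6(a) with $k=r$ and all $R_i$ singletons. The inputs are $\pi_{h,1},\dots,\pi_{h,r},z_h$, restricted to free positions, and $T_0=\pi_{h,1}(a)$.

Fix all inputs except one permutation $\pi$. The transcript then carries at most $rc$ bits. Choose distinct free points $e_1,\dots,e_v$ uniformly at random, where $v=64r^3c$. The chain rule gives
$$\sum_{j\le v}I\big(\pi(e_j);\Pi\mid\pi(e_1),\dots,\pi(e_{j-1})\big)\le rc .$$
Given only the earlier images, $\pi(e_j)$ is within distance $v/b$ of uniform. By Pinsker's inequality and convexity, the quantity $\eta$ for this table is at most
$$\frac vb+\sqrt{\frac{rc}v}\le\frac1{4r}.$$
The same bound holds for $z_h$ by (1). Lemma 6 now gives
$$\mathbb E\,|\mathbb E[Y_h\mid\Pi]|=2\Delta(Y_h\mid\Pi)\le\tfrac12.\tag{6}$$

*All strands.* Let $Q$ be a product set of inputs to strand $h$, and let $j$ be a time in that strand's speaking schedule. Define $U_h(Q,j)$ as the maximum of
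$$\sum_{\text{leaves }Q'}\big|\mathbb E[Y_h\mathbf 1_{Q'}]\big|$$
over all ways to complete a single-strand protocol from $Q$ at time $j$.

A node of the joint protocol tree corresponds to a set $Q_1\times\dots\times Q_m$ and times $j_1,\dots,j_m$. We claim that the sum of $|\mathbb E[Y\mathbf 1_{\text{leaf}}]|$ over the leaves below this node is at most $\prod_hU_h(Q_h,j_h)$.

At a leaf, this follows from the independence of the strands. At an internal node, the message partitions just one $Q_h$. That partition is a legal single-strand move, so the $U_h$-values of the parts sum to at most $U_h(Q_h,j_h)$. The claim follows by induction from the leaves.

At the root, (6) gives $\mathbb E\,|\mathbb E[Y\mid\Pi]|\le2^{-m}$. ∎

Next we hide a whole table. Fix $\theta\in(0,1)$ and a map $s:[t']\to\{0,1\}^b$. Independently for each of $M$ entries $e$:

1. Choose $T(e)\in[t']$ uniformly.
2. Independently, declare $e$ *blank* with probability $\theta$.
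3. Draw an encoding $E_e$ from $\nu$ if $e$ is blank, and from $\nu_{s(T(e))}$ otherwise.

Each player receives its component of all $M$ encodings, and nothing else.

The blank entries make a conditional information argument possible, as in [BJKS04]. We combine it with message compression by rejection sampling, as in [JRS03].

**Lemma 8.** *For every deterministic $r$-round protocol with total communication $S$,*
$$\mathbb E_e\,\Delta(T(e)\mid\Pi)=O\!\left(\frac{r^4}{b}\Big(\frac S{\theta M}+mr^2\Big)+b\,2^{-m}\right).$$

*Proof.* We may assume $b\ge1536r^4$, since otherwise the bound is trivial. Put $\tau=\lfloor b/(1536r^4)\rfloor$ and $\zeta=b2^{-m}$. Let $\kappa=mr(r+1)$ be the number of messages.

*Isolating one entry.* Let $Z_e$ record whether $e$ is blank and, if it is not, the encoding $E_e$. Given all the $Z_e$, the blank encodings are independent. Therefore
$$S\ge\sum_eI(E_e;\Pi\mid Z)=\theta\sum_eI(E_e;\Pi\mid Z_{-e},\ e\text{ blank}).$$

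Fix $e$ and a value of $Z_{-e}$. The components of the other blank entries are independent across players, so they act as private coins. This gives a private-coin protocol $\mathcal P$ whose input is the single encoding $E_e$. Let $\iota$ be the mutual information between its input and its transcript under $\nu$. Averaged over $e$ and $Z_{-e}$, we have $\mathbb E\,\iota\le S/(\theta M)$.

Let $P_j$ be the law of message $j$ given the input and the earlier messages. It depends on the input only through the speaker's component. Let $\bar P_j$ be its law under $\nu$ given only the earlier messages. Evaluating both at the message actually sent,
$$\iota=\sum_j\mathbb E_\nu\log(P_j/\bar P_j).$$
The negative part of each logarithm has expectation at most $1$, because $x\log(1/x)\le1$. By Markov's inequality,
$$\sum_j\Pr_\nu[P_j>2^\tau\bar P_j]\le(\iota+\kappa)/\tau.\tag{7}$$

*Compression.* We simulate $\mathcal P$ with short messages. At step $j$, the speaker computes
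$$H=\{y:P_j(y)\le2^\tau\bar P_j(y)\},\qquad\gamma=P_j(H),$$
and aborts with probability $1-\gamma$. Otherwise the speaker scans $2^{2\tau}$ public samples from $\bar P_j$, accepting a sample $y$ with probability $\mathbf 1_H(y)P_j(y)/(2^\tau\bar P_j(y))$. The speaker sends the index of the first accepted sample, and aborts if there is none.

Each message fits in $3\tau$ bits. The second kind of abort has probability at most $\gamma\exp(-\gamma2^\tau)\le2^{-\tau}$. Each $y$ is produced with probability at most $P_j(y)$.

Consequently, on every input, every partial transcript is produced with at most its probability under $\mathcal P$. The distance between the simulation's outcome and the true transcript is therefore the abort probability. By (7), under $\nu$ this probability is
$$\alpha\le(\iota+2\kappa)/\tau .$$

Lemma 7 applies to the simulation. Its outcomes under $\nu$ and under any $\nu_s$ are thus within distance $\zeta$. In particular, it aborts under $\nu_s$ with probability at most $\alpha+\zeta$. By the triangle inequality, the transcripts of $\mathcal P$ under $\nu$ and $\nu_s$ are within distance $2\alpha+2\zeta$.

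*Conclusion.* The variable $Z_{-e}$ is independent of entry $e$. So, for each $J$, the law of $\Pi$ given $T(e)=J$ is within $\mathbb E_{Z_{-e}}[2\alpha+2\zeta]$ of its law given that $e$ is blank. The latter law does not depend on $J$. Since $T(e)$ is uniform,
$$\Delta(T(e)\mid\Pi)\le4\,\mathbb E_{Z_{-e}}[\alpha]+4\zeta .$$
Averaging over $e$ proves the lemma. ∎

## 5. Proof of Theorem 2

### Parameters

Put $k=r=p$ and
$$t=4^k,\quad m=k^5,\quad \ell=m(2k+1)+2,\quad g=10^4k,\quad\theta=1/g,\quad q=g\ell .$$
Take one gadget from Lemma 5 with these parameters. It satisfies $|R|\ge16^k$ and $\log|R|=O(k^3\log k)$.

For $1\le i\le k$, let $R_i=R$, $L_i=L$, $t_i=t$ and $\sigma^i_J=\sigma_{J,0}$. For the last coordinate, let $R_{k+1}=\{*\}$, $L_{k+1}=[4]$, $t_{k+1}=4$ and $\sigma^{k+1}_J(*)=J$. The set $R_0$ is chosen below.

Define $\Omega$, $F_i$, $V_i$, $v_i$, the uniform tables $T_i$ and the sources as in Section 3.

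For $1\le i\le k$, let
$$F_i'=L_{i+1}\times R_{i+2}\times\dots\times R_{k+1},\qquad b_i=|F'_i| .$$
Then $|F_i|\le b_i\le q|F_i|$. Identify $F'_i$ with $[b_i]$. Applying $\sigma^{i+1}_{J}$ to the first coordinate gives an injection $\psi_J:F_i\to F'_i$. Let $s_i(J)\in\{0,1\}^{b_i}$ be the indicator of its image.

Encode $T_i$ as in Section 4, with $b=b_i$ and $s=s_i$. Let $X_i$ consist of $T_i$, its blank flags and its encodings, and let $X_0=T_0$. The $X_i$ are independent.

### The graph

Each level-$i$ encoding defines a *circuit*, which is a digraph with $\ell$ layers of arcs. Its first vertex layer is $F_i$, its last is $F_i'$, and all others are copies of $[2b_i]\times\{0,1\}$. The arc layers are as follows, in order.

1. All arcs from $F_i$ to $[b_i]\times\{0\}$.
2. For each strand $(\pi_1,\dots,\pi_r,z)$, a sequence of $2r+1$ perfect matchings. The first $r$ apply $\pi_1,\dots,\pi_r$ to the first coordinate. The next maps $(a,c)$ to $(a,c\oplus z(a))$. The last $r$ apply $\pi_r^{-1},\dots,\pi_1^{-1}$ to the first coordinate.
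3. The arcs $(a,1)\to a$ for $a\in[b_i]$.

Each arc layer depends on at most one component. For $a\in[b_i]$, the middle layers carry $(a,0)$ to $(a,\mathrm{val}(a))$. So if the encoding has value $s_i(J)$, then:

- only the outputs in $\psi_J(F_i)$ can be reached from the inputs;
- there are vertex-disjoint paths joining each $f\in F_i$ to $\psi_J(f)$.

Level $i$ of the full digraph has vertex layers
$$R_0\times\dots\times R_{i-1}\times(\text{gadget layer }h)\times(\text{circuit layer }h),\qquad 0\le h\le\ell .$$
Its first layer is $V_i$ and its last is $V_{i+1}$. For each entry $(\omega_{\le i},J)$, and each arc $f\to f'$ in arc layer $h$ of that entry's circuit, include the arc
$$\big(\omega_{<i},\,\sigma_{J,h-1}(\omega_i),\,f\big)\longrightarrow\big(\omega_{<i},\,\sigma_{J,h}(\omega_i),\,f'\big).$$
Repeated arcs are again kept once.

Every layer has at most $4q^2|\Omega|$ vertices, so
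$$W\le4k\ell q^2|\Omega|=O(k^{21})\,|\Omega|.\tag{8}$$

Let $G$ be the associated bipartite graph. With $|R_0|=1$ it has $2^{O(k^4\log k)}$ vertices, which is at most $n$ for large $k$. Choose $|R_0|$ as large as possible subject to $G$ having at most $n$ vertices, and pad with isolated vertices. Then $n\le k^{O(1)}|\Omega|$.

### Large matchings reveal the last pointers

Now call $\omega_{\le i}$ *good* if, for every $1\le j\le i$, we have $\omega_j\in B_{I_j(\omega)}$ and the entry $(\omega_{\le j},I_j(\omega))$ is not blank. Since $R_{k+1}$ is a singleton, we identify $\omega$ with $\omega_{\le k}$.

Let $\beta$ be the fraction of $\omega\in\Omega$ that are not good. The blank flags are independent of the tables, so
$$\mathbb E\beta\le k(\ell/q+3/g+\theta)=5\cdot10^{-4}.$$

Each good $\omega$ has a source–sink path through the vertices $v_i(\omega,I_i(\omega))$. At level $i$ it uses one of the disjoint paths in the circuit of the entry $(\omega_{\le i},I_i(\omega))$.

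These source–sink paths are vertex-disjoint. A vertex at level $i$ determines $\omega_{<i}$, hence $I_i(\omega)$, and hence $\omega_i$ by injectivity. Within one circuit the paths are disjoint. By Lemma 4, the maximum matching has size between $W-\beta|\Omega|$ and $W$.

**Claim.** *Every reachable vertex of $V_{i+1}$ with a good prefix has the form $v_{i+1}(\omega,I_{i+1}(\omega))$.*

*Proof.* For $i=0$ this is the definition of the sources.

For $i\ge1$, let the prefix be $\omega_{\le i}$, and consider the level-$i$ portion of a path from a source to the vertex. This portion starts at a reachable vertex of $V_i$ with the good prefix $\omega_{<i}$. By induction, its gadget coordinate lies in $\sigma_{I_i(\omega),0}(R)$.

For each arc of this portion, choose an entry that generates it. Projecting onto the gadget gives a labelled path ending at $\omega_i\in B_{I_i(\omega)}$. By Lemma 5, every chosen entry is $(\omega_{\le i},I_i(\omega))$.

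The portion therefore stays inside that entry's circuit. The entry is not blank, so its value is $s_i(I_{i+1}(\omega))$. Hence the portion ends in the image of $\psi_{I_{i+1}(\omega)}$. ∎

The sinks are the pairs $(\omega,J)\in\Omega\times[4]$. By the claim, for good $\omega$ only the sink $(\omega,I_{k+1}(\omega))$ is reachable.

For large $k$, (8) gives $k^{-22}W\le0.01|\Omega|$. By Lemma 4, a $(1-k^{-22})$-approximate matching then contains at least $(0.99-\beta)|\Omega|$ disjoint source–sink paths. At most $4\beta|\Omega|$ of them end at sinks whose prefix is not good.

Given the output matching and $X_0$, follow the walks of Lemma 4 from the sources. If some walk ends at $(\omega,J)$, guess $I_{k+1}(\omega)=J$. Break ties, and fill in missing guesses, arbitrarily.

If the algorithm succeeds with probability at least $2/3$, the guess for a random $\omega$ is correct with probability at least
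$$\tfrac23\cdot0.99-5\,\mathbb E\beta>0.6.\tag{9}$$

### The lower bound

Suppose a $k$-pass algorithm uses at most $2^kn$ bits, and fix its random bits as before.

Stream the levels in the order $k,\dots,1$, followed by the identity edges of $V_1$, which depend only on $X_0$. Split each level into $m(r+1)$ pieces, one for each component, containing the arc layers that depend on that component. Order the pieces as in Section 4. Add the edges that depend on no input to the first piece of the stream.

Write down the memory state after each piece and at the end of each pass. The transcript has length
$$S\le k^{O(1)}2^k|\Omega| .$$
Grouping the pieces of each level gives a protocol of form (a) in Lemma 6.

For $i<k$, fix $X_{-i}$. The messages of the other levels are then determined by the messages before them. What remains is an $r$-round protocol of the kind in Lemma 8, with $M=N_it$ entries. We have
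$$|\Omega|\le N_ib_i,\qquad 16^k\le b_i\le2^{O(k^4\log k)} .$$
Lemma 8 therefore gives
$$\eta_i\le k^{O(1)}\Big(\frac{2^k}t+\frac1{b_i}\Big)+O\big(b_i2^{-k^5}\big)\le k^{O(1)}2^{-k}.$$

For $i=k$, we have $N_k=|\Omega|$, and (1) gives
$$\eta_k\le\sqrt{S/(N_kt)}\le k^{O(1)}2^{-k/2}.$$

By Lemma 6, the guess is correct with probability at most $1/4+k^{O(1)}2^{-k/2}$. For large $k$ this contradicts (9). ∎

### Proof of Corollary 3

Suppose first that $\varepsilon^{-1/22}\ge(\log\log n)^2$. Take $p=\lfloor\varepsilon^{-1/22}\rfloor$. For large $n$ we have $p^5\le\log n$ and $2^p\ge\log^an$. By Theorem 2, more than $p$ passes are needed.

Otherwise take $p=\lfloor\varepsilon^{-1/88}\rfloor$, so that $1\le p\le\sqrt{\log\log n}$. Since $\varepsilon\le1/20$, we have $\varepsilon\le1/(4ep^2)\le\varepsilon_p/2$. For large $n$, Theorem 1 applies with $\delta=1/2$ and $D=\log^an$. Again more than $p$ passes are needed. ∎

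## 6. What remains open

For constant $\varepsilon$, the pass complexity now lies between $\Omega(\varepsilon^{-1/2})$ and $O(\varepsilon^{-2})$. We do not determine the exponent.

Our bounds concern algorithms that output a matching. Whether estimating its size in semi-streaming space also needs polynomially many passes remains open.
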